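# The Rate of Vacuum Decay in Field Theory

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove the Callan–Coleman formula for the decay rate of a false vacuum, pre-factor included, in an interacting continuum field theory. The theory is a scalar with a polynomial potential in 1+1 dimensions, on a circle, in the limit $\hbar\to0$. The proof starts from the Hamiltonian and uses no WKB matching condition, dilute gas or continuation of a negative mode. Under unitary evolution the false vacuum emits bubbles at the Callan–Coleman rate. If the bubbles are absorbed after they emerge, this rate is the width of an isolated complex eigenvalue, and the decay is exponential with an error that vanishes uniformly in time. The only assumptions concern the classical theory, and we verify them for every tilted quartic double well on a large circle. With an ultraviolet cutoff the argument applies in any dimension.

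## 1 Introduction

The theory of false vacuum decay goes back to Kobzarev, Okun and Voloshin, and to Coleman [1]. Callan and Coleman [2] supplied the pre-factor. For a scalar field on a circle of length $L$ their formula reads

$$\Gamma_{\rm CC}=L\,\frac{\|\partial_t\phi_b\|\,\|\partial_x\phi_b\|}{2\pi\hbar}\;|\mathcal D|^{-1/2}\,e^{-B/\hbar}.\tag{1}$$

Here $\phi_b$ is the bounce, $B$ is its action, and $\mathcal D$ is the renormalized ratio of fluctuation determinants with the zero modes removed. The norms are $L^2$ norms, and on the plane both equal $\sqrt B$.

The usual derivation extracts an imaginary part from a real functional integral, and its status is still debated. De Alwis [3] replaced it by a WKB treatment of the functional Schrödinger equation, in which the false vacuum is a resonance. He assumed that the one-dimensional matching conditions survive the transverse fluctuations, and obtained a different pre-factor. Durakovic et al. [4] showed how the imaginary part of the bounce cancels in a confining quantum mechanical potential. They left open whether (1) receives additional contributions in the continuum.

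On a circle the spectrum is discrete, so one must say what a rate means. One can observe the closed system until the classical bubble first returns to its initial state. Or one can absorb the bubbles after they emerge, which is a standard way to compute resonances [5]. We prove that both definitions give (1). The precise statements are (27), (30) and (31). To our knowledge these are the first rigorous sharp asymptotics of a tunneling rate in an interacting continuum field theory.

The idea is to define a false vacuum state $\Psi$ by a positive Euclidean integral over paths that have not crossed the barrier. This state solves the Schrödinger equation up to a source, which is a Gaussian wave packet at the exit point of the bounce. The rate follows from the real time motion of that packet. Section 2 treats the classical problem, section 3 derives the rate, and section 4 gives applications and discusses earlier work. Four estimates on functional integrals are proved in the Appendix.

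## 2 The Hamiltonian and the bounce

Let $V(\phi)=\frac12m^2\phi^2+P(\phi)$, with $m>0$ and $P=O(\phi^3)$. We take $V$ to be a polynomial of degree $2n$, with positive leading coefficient, which is negative somewhere. Put $\varepsilon=\sqrt\hbar$ and write the physical field as $\varepsilon\phi$. The Hamiltonian divided by $\hbar$ is

$$H=H_0+\varepsilon^{-2}\int_0^L :\!P(\varepsilon\phi)\!:dx .\tag{2}$$

Normal ordering refers to the Fock vacuum $\Omega$ of the free Hamiltonian $H_0$ of mass $m$. We use the Schrödinger representation, in which $\Omega=1$. The operator $H$ is bounded below, is essentially self-adjoint on $C^\infty(H_0)$, has compact resolvent, and obeys the Feynman–Kac formula [6].

Throughout, $L$ is fixed and $c,C$ are positive constants independent of $\varepsilon$. For configurations on the circle, distances refer to the $L^2$ norm $|u|$. A *cylinder function* is a smooth function of finitely many modes of the field, bounded together with its derivatives. Such functions separate disjoint compact sets. *Invariant* means invariant under the spatial translations $J_x$.

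The potential energy and the classically allowed region beyond the barrier are

$$U[u]=\int\left(\tfrac12u'^2+V(u)\right)dx,\qquad \Sigma=\{u\neq0:\ U[u]\le0\}.$$

The set $\Sigma$ is bounded in $H^1$ and stays away from $0$, so it is compact in $L^2$ and in $C^0$. With $Y[u]=\int(u'^2+u^2+u^{2n})dx$ we have

$$U\ge cY-C\ \text{ everywhere},\qquad U\ge c_\delta Y\ \text{ where }\ {\rm dist}(u,\Sigma)\ge\delta .\tag{3}$$

The second bound is clear for small and for large $u$, and follows by compactness in between. A *stabilizer* is a cylinder function $K\ge0$ which vanishes near $0$ and has $U+K>0$ on $\Sigma$. For the same reason $U+K\ge cY$ everywhere.

A *bounce* is a solution of $-\Delta\phi+V'(\phi)=0$ in $H^1(\mathbb R\times S^1)$ which is even in $t$ and not identically zero at $t=0$. We make two assumptions.

* **(I)** No static solution other than $0$ has $U=0$.
* **(II)** The bounce $\phi_b$ of least action is unique up to translation, and $u_0=\phi_b(0,\cdot)$ has minimal period $L$. The kernel of $-\Delta+V''(\phi_b)$ is spanned by $Z_t=\partial_t\phi_b$ and $Z_x=\partial_x\phi_b$.

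The determinant in (1) is

$$\mathcal D=\lim_{\nu\downarrow0}\nu^{-2}\,{\det}_2\!\left[1+P''(\phi_b)(-\Delta+m^2+\nu)^{-1}\right].\tag{4}$$

The Carleman determinant $\det_2$ omits the tadpole, which is the term that normal ordering removes.

### 2.1 Paths under the barrier

For $u\in\mathcal X=H^1((-\infty,0]\times S^1)$ let $S(u)=\int_{-\infty}^0(\frac12|\dot u|^2+U[u])dt$. Call $u$ *interior* if $u(t)\notin\Sigma$ for $t<0$, so that its Lagrangian is non-negative. Let $b$ be the infimum of $S$ over interior paths that end on $\Sigma$. By (3), $b>0$. Define

$$\mathcal A=\{u\ \text{interior}:\ S(u)\le b\}.$$

We first show that $\mathcal A$ is weakly compact. Since $V''$ is bounded below,

$$U[(1-r)y+ry_1]\le(1-r)U[y]+r\left(U[y_1]+C_1|y-y_1|^2\right),\qquad 0\le r\le1.\tag{5}$$

Each $y\in\Sigma$ has a nearby $y_1$ for which the last bracket is negative. If $U[y]<0$ take $y_1=y$; otherwise (I) allows a small step downhill. By compactness there is a $\delta>0$ such that the bracket can be made $\le-c$ for every $y$ within $\delta$ of $\Sigma$. If $U[y]>0$, the segment then meets $\Sigma$ within a distance $CU[y]$. Traversing it at speed $U[y]^{1/2}$ costs action at most $CU[y]^{3/2}$.

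Let $u\in\mathcal A$ and $e(t)=\int_t^0U[u]\,dt'$. When $u(t)$ is within $\delta$ of $\Sigma$, complete the path along such a segment. The definition of $b$ gives $e(t)\le CU[u(t)]^{3/2}$, that is, $-(e^{1/3})'\ge c$. Hence

$$\text{time spent within $\delta$ of $\Sigma$ after time $t$}\ \le\ C\,e(t)^{1/3}.\tag{6}$$

With (3), this shows that $\mathcal A$ is bounded in $\mathcal X$.

Suppose a weak limit of $u_j\in\mathcal A$ first met $\Sigma$ at $t'<0$. By lower semicontinuity the action of $u_j$ before $t'$ would tend to $b$, and its action after $t'$ to zero. Then $u_j$ would stay near $\Sigma$ on $[t',0]$, contradicting (6). So $\mathcal A$ is weakly compact.

The infimum $b$ is attained. Indeed, stop each path of a minimizing sequence when its action reaches $b$. The resulting paths lie in $\mathcal A$, and by (3) their endpoints approach $\Sigma$.

A minimizer $u$ solves the field equation for $t<0$, with $\frac12|\dot u|^2=U$. To see that it arrives at rest, put $\omega(s)=\int_{-s}^0|\dot u|^2dt$ and $l=|u(-s)-u(0)|\le\sqrt{s\omega}$. Compare $u$ with the segment from $u(-s)$ to $u(0)$, whose least action is its length in the metric $2U|du|^2$. By (5),

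$$\omega\le l\left(\tfrac23\sqrt{\omega'}+Cl\right).$$

So $\omega\le\frac12s\omega'$ for small $s$, and $\omega=O(s^2)$. This gives the Neumann condition in weak form, and the even extension of $u$ is a bounce.

Conversely, a bounce has $\frac12|\dot\phi|^2=U\ge0$ and lies on $\Sigma$ at $t=0$. Its action is therefore at least $2b$, and by (I) equality requires its first half to be interior. Thus $B=2b$, and the minimizers form the orbit $\mathcal O=\{J_x\phi_b\}\subset\mathcal X$.

Minimality implies that the Hessian

$$q(h)=\int_{t<0}\left(|\nabla h|^2+V''(\phi_b)h^2\right)$$

is non-negative on functions vanishing at $t=0$. Its null vector $Z_t$ is then the Dirichlet ground state, and has one sign. By Hopf's lemma $j\equiv\partial_tZ_t(0)=U'[u_0]$ has a strict sign. Replacing $\phi$ by $-\phi$ if necessary, the total force satisfies

$$F[u_0]>0,\qquad F[u]\equiv-\int V'(u)\,dx.\tag{7}$$

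### 2.2 A dividing surface in path space

Fix an integer $\tau\ge1$. The set $\{u(t):u\in\mathcal A,\ t\le-\tau\}$ equals $\{u(-\tau):u\in\mathcal A\}$, so it is compact and disjoint from $\Sigma$. Choose an invariant stabilizer $K$ that vanishes near this set, and put

$$f(u)=S(u)+\int_{-\infty}^{-\tau}K(u(t))\,dt .\tag{8}$$

Then $f=S$ near $\mathcal A$, and $f$ is weakly lower semicontinuous with bounded sublevel sets. If $u_j\to\phi_b$ weakly and $\limsup f(u_j)\le b$, the convergence is strong. This is because the potential terms converge on finite time intervals, while $U+K\ge cY$ controls the tails.

Let $\mathcal B$ be the weakly compact set of paths with $f\le b$ that meet $\Sigma$ during $[-\tau,0]$. A path that meets $\Sigma$ only before $-\tau$ has a non-negative integrand in (8), and so has $f>b$. Therefore

$$\{f\le b\}=\mathcal A\cup\mathcal B,\qquad\mathcal A\cap\mathcal B=\mathcal O.\tag{9}$$

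Both sets accumulate at $\mathcal O$: the bounce may stop early, or it may arrive early and wait at $u_0$. So in a slice transverse to $\mathcal O$, the set $\{f\le b\}\setminus\{\phi_b\}$ is locally disconnected. By (II) and the Morse lemma, $q$ has exactly one negative direction, and $\mathcal A$ and $\mathcal B$ are locally the two halves of a double cone.

We now build a function $Q$ that separates them. As coordinates we use integrals of $u$ against finitely many functions $\chi(t)e^{2\pi ikx/L}$, with $\chi\in C_c^\infty(-\tau,0)$.

By approximating the negative mode, choose such a linear functional $\ell_1$ with $\ell_1(Z_x)=0$ and with $q$ positive definite on $\ker\ell_1$ modulo $Z_x$. Since $q$ does not depend on $\tau$, we may choose $\ell_1$ first and then $\tau$. Since $q(Z_t)=0$, we have $\ell_1(Z_t)\ne0$, and we normalize $\ell_1(Z_t)=1$.

With enough coordinates $\mathcal O$ is an embedded circle. Nearest point projection defines an angle $\alpha$ near it, with $\alpha(\phi_b)=0$ and $\alpha(J_xu)=\alpha(u)+x$. Consider the invariant function $Q_1(u)=\ell_1(J_{-\alpha(u)}u-\phi_b)$. By Taylor's theorem it does not vanish on the punctured cone, and it changes sign along the negative mode. The bounce stopped early shows that it is negative on the half $\mathcal A$.

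By the remark on strong convergence, these signs hold on a neighborhood of $\mathcal O$ in $\{f\le b\}$ defined by finitely many coordinates. Let $0\le\zeta\le1$ be an invariant cylinder function supported there and equal to $1$ near $\mathcal O$. On the support of $1-\zeta$, the restrictions of $\mathcal A$ and $\mathcal B$ to $[-\tau,0]$ are disjoint compact sets. Take an invariant cylinder function $Q_2$ that is negative on the first and positive on the second. Then

$$Q=\zeta Q_1+(1-\zeta)Q_2$$

is negative on $\mathcal A\setminus\mathcal O$ and positive on $\mathcal B\setminus\mathcal O$.

Subtracting a multiple of $Q$ from $\alpha$, we may assume that $\ell_2=d\alpha|_{\phi_b}$ has $\ell_2(Z_t)=0$ and $\ell_2(Z_x)=1$. For a large constant $\kappa$, fixed from now on, the form

$$q_\kappa=q+\kappa(\ell_1^2+\ell_2^2)$$

is coercive, and with $Q_+=\max(Q,0)$,

$$f+\tfrac12\kappa Q^2>b\ \text{ outside }\mathcal O,\qquad f+\tfrac12\kappa Q_+^2>b\ \text{ outside }\mathcal A.\tag{10}$$

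The first inequality holds on a fixed neighborhood of $\mathcal O$ by coercivity. Counterexamples with $\kappa\to\infty$ would accumulate weakly, hence strongly, on $\{f\le b,\ Q=0\}=\mathcal O$, so it holds everywhere. The second follows from the first and (9).

## 3 Flat space tunneling without matching conditions

We need two facts about spectra, proved in the Appendix.

**(A)** Let $\tilde H$ and $\tilde U$ be built from any polynomial $\tilde V$ of degree $2n$ with positive leading coefficient, using the same $H_0$. For any cylinder function $G$,
$$\varepsilon^2\tilde H+G(\varepsilon\phi)\ge\inf(\tilde U+G)-o(1).$$

**(B)** For any stabilizer, $H_K=H+\varepsilon^{-2}K(\varepsilon\phi)$ has lowest eigenvalue $E_0=O(\varepsilon^2)$ and gap $m+o(1)$. Its ground state is $\Omega+O(\varepsilon)$. It has an $L^2$ expansion to all orders in $\varepsilon$, with coefficients that are polynomials in the field.

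Let $\mathbb E$ be the free Euclidean expectation and $\Theta$ the time reflection. For a real functional $X$ of the field at $t\le0$, the Markov property gives

$$\big\|\mathbb E[X\,|\,\phi(0)]\big\|^2=\mathbb E[X\,\Theta X].\tag{11}$$

Take $T=\lceil C_2/\varepsilon^2\rceil$ with $C_2$ large. For a functional $G$ of the path on $[-\tau,0]$ define the state

$$[G]=e^{E_0T}\,\mathbb E\big[G(\varepsilon\phi)e^{-I_T}\,\big|\,\phi(0)\big],\qquad \varepsilon^2I_T=\int_{-T<t<0}\!:\!P(\varepsilon\phi)\!:+\int_{-T}^{-\tau}\!K(\varepsilon\phi)\,dt.\tag{12}$$

Note that $e^{E_0T}=O(1)$. Fix a finite set of spatial modes containing all those used in our cylinder functions. Let $R(u)$ be the supremum of their size over $[-\tau,0]$. The third estimate is the following.

**(C)** If $G\in[0,\infty]$ is a lower semicontinuous function of the path of these modes on $[-\tau,0]$, in the uniform topology, then
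$$\big\|[(1+R)e^{-G/\varepsilon^2}]\big\|\le e^{-(\inf(f+G)-o(1))/\varepsilon^2}.$$

Our false vacuum state is

$$\Psi=[\theta(Q)],\qquad\theta(Q)=\sqrt{\frac{\kappa}{2\pi\varepsilon^2}}\int_Q^\infty e^{-\kappa r^2/2\varepsilon^2}dr\ \le\ e^{-\kappa Q_+^2/2\varepsilon^2}.$$

Compare it with $e^{-T(H_K-E_0)}\Omega=[\exp(-\varepsilon^{-2}\int_{-\tau}^0K\,dt)]$. Where $R$ is small the two insertions differ by $O(e^{-c/\varepsilon^2})$. Elsewhere each gives an exponentially small state, by (C) and (10). So (B) gives

$$\Psi=\Omega+O(\varepsilon).\tag{13}$$

By (C) and (10) we also have

$$\big\|[\theta(Q)1_{\mathcal C}]\big\|\le e^{-(b+c)/\varepsilon^2}\tag{14}$$

for any closed condition $\mathcal C$ on these modes that no path of $\mathcal A$ satisfies.

We now compute the source $\Phi=(H-E_0)\Psi$. Applying $e^{-s(H-E_0)}$ to $\Psi$ has two effects. It moves the insertion back in time by $s$, and it applies $e^{-s(H-E_0)}$ to the state $e^{-(T-\tau)(H_K-E_0)}\Omega$ at time $-\tau$. Differentiating at $s=0$ gives

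$$\Phi=[\theta'(Q)\dot Q]-\varepsilon^{-2}[\theta(Q)K(u(-\tau))]+O\big(\|e^{-\tau(H-E_0)}\|\,e^{-mT/2}\big).\tag{15}$$

Here $\dot Q=\partial_sQ(u(\cdot+s))|_{s=0}$, so $|\dot Q|\le CR$ and $\dot Q(\phi_b)=1$. The second term is $O(e^{-(b+c)/\varepsilon^2})$ by (14). So is the third for $C_2$ large, since $H\ge-C/\varepsilon^2$.

Next we fix the position of the bubble. Let $G_*=\frac12\kappa(Q^2+\bar\alpha^2)$, where $\bar\alpha^2\ge0$ is a cylinder function that depends only on $\alpha$ near $\mathcal O$. There we take it equal to $\alpha^2$ for small $\alpha$ and positive otherwise. Then $\phi_b$ is the only minimizer of $f+G_*$, with Hessian $q_\kappa$.

Near $\mathcal O$, the integral of $e^{-\kappa\bar\alpha^2/2\varepsilon^2}$ over translations is $\varepsilon\sqrt{2\pi/\kappa}$ up to an exponentially small error. Away from $\mathcal O$ we use (C) and (10). With $J=\int_0^LJ_x\,dx$ this gives

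$$\Phi=-\frac{\kappa}{2\pi\varepsilon^2}\,J\,[\dot Q\,e^{-G_*/\varepsilon^2}]+O\big(e^{-(b+c)/\varepsilon^2}\big).\tag{16}$$

Now shift $\phi=\phi_b/\varepsilon+\eta$, and let $D_0$ be the unitary displacement of the time zero field by $u_0/\varepsilon$. The Cameron–Martin density is the product of a factor from $t<0$ and its reflection. Conditioned on $\eta(0)$, the reflected factor is the square root of the density for the time zero shift, which is the multiplier in $D_0^{-1}$. Using the bounce equation we find

$$D_0^{-1}[\dot Q\,e^{-G_*/\varepsilon^2}]=e^{E_0T-b/\varepsilon^2}\,\mathbb E\big[\dot Q(\phi_b+\varepsilon\eta)\,e^{-A_T}\,\big|\,\eta(0)\big],\tag{17}$$

$$\varepsilon^2A_T=\varepsilon^2I_T(\eta+\phi_b/\varepsilon)+G_*(\phi_b+\varepsilon\eta)-\int_{t<0}\big(P(\phi_b)+\varepsilon P'(\phi_b)\eta\big).$$

The Gaussian approximation to this conditional expectation is

$$\gamma=\mathbb E[e^{-A_0}\,|\,\eta(0)],\qquad A_0=\tfrac12\int_{t<0}P''(\phi_b):\!\eta^2\!:+\tfrac12\kappa\big(\ell_1(\eta)^2+\ell_2(\eta)^2\big).$$

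Since $q_\kappa$ is coercive, $e^{-A_0-\Theta A_0}$ lies in $L^p$ for some $p>1$. Thus $\gamma$ is a positive, centered Gaussian wave functional, and it lies in the domain of every power of the number operator $\hat N$. The last estimate is the corresponding bound for the full integrand.

**(D)** For some $p>1$, $\ \mathbb E\,e^{-p(A_T+\Theta A_T)}\le C$.

Put $T'=\lceil\ln^2\varepsilon\rceil$ and integrate out the times before $-T'$. This replaces $T$ by $T'$ in (17) and inserts the wave functional $e^{-(T-T')(H_K-E_0)}\Omega$ at time $-T'$. For a small $\delta>0$, call $\eta$ good if three conditions hold:

* the inserted factor is within $\varepsilon^{1-\delta}$ of $1$;
* the terms of degree three and higher in $\eta$ that come from $P$ total at most $\varepsilon^{1-\delta}$;
* the chosen spatial modes of $\eta$ are at most $\varepsilon^{-\delta/3}$ throughout $[-T',0]$.

The other fields have probability $O(\varepsilon^\infty)$, meaning smaller than every power of $\varepsilon$. This follows from (B), the finiteness of all moments of polynomials in a Gaussian field, and the exponential decay of $\phi_b$. Their contribution to the expectation in (17), evaluated with $T$, is $O(\varepsilon^\infty)$ in norm by (11), (D) and Hölder's inequality. The same holds for their contribution to $\gamma$.

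For good $\eta$ the $K$ term vanishes and the integrand is $e^{-A_0}(1+O(\varepsilon^{1-\delta}))$. Terms supported in $t<-T'$ add only a factor that is $1+O(\varepsilon^\infty)$ in every $L^p$. So, up to $O(\varepsilon^\infty)$, the error is bounded *pointwise* by $C\varepsilon^{1-\delta}\gamma$. Since $D_0$ and $J$ preserve positivity,

$$\Phi=-\mathcal N\Big(JD_0\gamma+O\big(\varepsilon^{1-\delta}\|JD_0\gamma\|\big)+O(\varepsilon^\infty)\Big),\qquad\mathcal N=\frac{\kappa\,e^{-b/\varepsilon^2}}{2\pi\varepsilon^2}.\tag{18}$$

This takes the place of a matching condition at the turning point, and it includes all the transverse modes.

### 3.1 Motion of the wave packet

Let $u_s$ solve the real time equation $\ddot u=-U'[u]$, starting at rest from $u_0$, and put $z_s=(u_s,\dot u_s)$. Energy conservation gives $u_s\in\Sigma$. Let $t_{\rm rec}\le\infty$ be the first positive time at which $z_s$ is a translate of $z_0$. It is nonzero by (7).

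Fix $t_0<t_{\rm rec}$. The map $(s,x)\mapsto J_xz_s$ is injective on $[0,t_0]\times S^1$. Its two tangent vectors are independent at $s=0$, and hence at all $s$ by the linearized flow. So it is an embedding.

Let $D_s$ be the Weyl operator that displaces the field and its momentum by $z_s/\varepsilon$. Let $\gamma_s$ evolve from $\gamma$ under $H_0+\frac12\int P''(u_s):\!\phi^2\!:$. We use the following facts from Hepp's method [7]. The quadratic evolution keeps every norm $\|(\hat N+1)^k\gamma_s\|$ bounded on finite time intervals. For a suitable phase $\vartheta(s)$, the packet $\xi_s=e^{i\vartheta}D_s\gamma_s$ obeys

$$\mathcal U(s)\xi_0=\xi_s-i\varepsilon\int_0^s\mathcal U(s-r)\,e^{i\vartheta(r)}D_r\rho_r\,dr,\qquad\mathcal U(s)\equiv e^{-is(H-E_0)}.\tag{19}$$

The remainder $\rho_s=\sum_{k\ge3}\frac{\varepsilon^{k-3}}{k!}\int P^{(k)}(u_s):\!\phi^k\!:\gamma_s$ is bounded in the same norms.

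If $\psi,\psi'$ are bounded in these norms, then for $s,s'\in[0,t_0]$, $|x|\le L/2$ and every $k$,

$$|\langle D_{s'}\psi',J_xD_s\psi\rangle|\le C_k\Big(1+\frac{|s-s'|+|x|}{\varepsilon}\Big)^{-k}.\tag{20}$$

This is Chebyshev's inequality for the field operator that the relative displacement shifts. In particular $\|JD_s\psi\|\le C\varepsilon^{1/2}$. Since $J$ commutes with $H$, (18) and (19) give

$$\mathcal U(s)\Phi=-\mathcal N\big(J\xi_s+O(\varepsilon^{3/2-\delta})\big).\tag{21}$$

By (20), only overlaps with $s-s'=\varepsilon\sigma$ and $x=\varepsilon y$ matter. By (19) they equal $\langle\xi_0,J_{\varepsilon y}\mathcal U(\varepsilon\sigma)\xi_0\rangle+O(\varepsilon)$.

Because $U[u_0]=0$, the operator $\varepsilon D_0^{-1}(H-E_0)D_0$ tends to $\phi(j)$ on finite Fock vectors with finitely many modes. These vectors form a core for $\phi(j)$, so the unitary groups converge strongly. In the same way the rescaled generator of translations tends to the momentum operator $\pi(u_0')$. The two limits commute, and $\gamma$ is real. Therefore, uniformly in $s'$,

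$$\langle\xi_{s'},J_{\varepsilon y}\,\xi_{s'+\varepsilon\sigma}\rangle\to\|\gamma\|^2e^{-(v_E\sigma^2+v_Py^2)/2},$$

where $v_E$ and $v_P$ are the variances of $\phi(j)$ and $\pi(u_0')$ in the state $\gamma$. By (20) the convergence is dominated.

Let $g$ be a real function on $[0,t_0]$, possibly depending on $\varepsilon$. Suppose its $L^2$ norm is bounded, and its supremum and Lipschitz constant are $O(\varepsilon^{-1/3})$. The overlap kernel acts on $g$ as an approximate identity, so (21) and Schur's test give

$$\Big\|\int_0^{t_0}g(s)\,\mathcal U(s)\Phi\,ds\Big\|^2=\Gamma\Big(\int g^2ds+o(1)\Big),\qquad\Gamma\equiv\frac{2\pi L\,\varepsilon^2\mathcal N^2\|\gamma\|^2}{\sqrt{v_Ev_P}}.\tag{22}$$

For an invariant cylinder function $\chi$, the vector $(\chi(u_s+\varepsilon\phi)-\chi(u_s))\gamma_s$ is $O(\varepsilon)$ in all the norms above. Hence also

$$\big\|(\chi(\varepsilon\phi)-\chi(u_s))\,\mathcal U(s)\Phi\big\|\le C\varepsilon^{1/2-\delta}\sqrt\Gamma,\qquad\|\Phi\|\le C\varepsilon^{-1/2}\sqrt\Gamma.\tag{23}$$

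### 3.2 The pre-factor

Split the field into parts even and odd in $t$. These are the Neumann (N) and Dirichlet (D) problems on the half cylinder, with null vectors $Z_x$ and $Z_t$ respectively. The determinant (4) factorizes as $\mathcal D=\mathcal D_N\mathcal D_D$, and by (11)

$$\|\gamma\|^{-4}={\rm Det}_N(q_\kappa)\,{\rm Det}_D(q_\kappa).$$

Here ${\rm Det}$ means $\det_2$ for the term $P''(\phi_b)$. Adding $\kappa\ell^2$ to a form $\tilde q$ multiplies it by $1+\kappa\langle\ell,\tilde q^{-1}\ell\rangle$. Regulating the null vectors as in (4), we get

$${\rm Det}_D(q+\kappa\ell_1^2)=\frac{2\kappa\mathcal D_D}{\|Z_t\|^2},\qquad{\rm Det}_N(q+\kappa\ell_2^2)=\frac{2\kappa\mathcal D_N}{\|Z_x\|^2}.$$

The factors of $2$ arise because the norms are taken over the whole cylinder. The remaining rank one terms multiply these by $1+\kappa g_D$ and $1+\kappa g_N$, where

$$g_D=\langle\ell_2,(q+\kappa\ell_1^2)_D^{-1}\ell_2\rangle,\qquad g_N=\langle\ell_1,(q+\kappa\ell_2^2)_N^{-1}\ell_1\rangle.$$

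In a real Gaussian state, the variance of the momentum is one quarter of the inverse covariance of the field. So $v_P=\frac12\min\{q_\kappa(h):h(0)=u_0'\}$. Writing $h=Z_x+k$ with $k(0)=0$,

$$v_P=\tfrac12\min_k\left\{q(k)+\kappa\ell_1(k)^2+\kappa(1+\ell_2(k))^2\right\}=\frac{\kappa}{2(1+\kappa g_D)}.\tag{24}$$

Next, $v_E=\frac12\langle\hat\jmath,(q_\kappa)_N^{-1}\hat\jmath\rangle$, where $\hat\jmath(h)=\int j\,h(0)\,dx$. Integration by parts gives $\hat\jmath(h)=q(Z_t,h)$. Since $\ell_2(Z_t)=0$, it follows that $(q+\kappa\ell_2^2)_N^{-1}\hat\jmath=Z_t$. Using $\hat\jmath(Z_t)=0$, $\ell_1(Z_t)=1$ and the rank one inversion formula,

$$v_E=-\frac{\kappa}{2(1+\kappa g_N)}.\tag{25}$$

Both $g_D$ and $g_N$ cancel in the product:

$$\frac{v_Ev_P}{\|\gamma\|^4}=-\frac{\kappa^4\,\mathcal D}{\|Z_t\|^2\|Z_x\|^2}.$$

Inserting this in (22), $\kappa$ cancels too, and

$$\Gamma=\Gamma_{\rm CC}.\tag{26}$$

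The result for the closed system now follows. We have $(\mathcal U(t)-1)\Psi=-i\int_0^t\mathcal U(s)\Phi\,ds$, whose squared norm is $\Gamma(t+o(1))$ by (22). Its overlap with $\Omega$ is $o(\sqrt\Gamma)$ by (21), since $z_s\ne0$. By (13) the same is true of its overlap with $\Psi$. Thus, under (I) and (II), the normalized state $\hat\Psi=\Omega+O(\sqrt\hbar)$ satisfies

$$\boxed{\,1-\big|\langle\hat\Psi,e^{-itH}\hat\Psi\rangle\big|^2=\Gamma_{\rm CC}\,t\,\big(1+o(1)\big)\quad\text{as }\hbar\to0,\ \text{ for each }0<t<t_{\rm rec}.}\tag{27}$$

### 3.3 The resonance and its lifetime

Equation (27) concerns a prepared state and times much shorter than the lifetime. Absorbing the bubbles removes both restrictions.

Let $\mathcal I=\{u(0):u\in\mathcal A\}$. This compact set consists of the configurations that can be reached under the barrier with action at most $B/2$. It meets $\Sigma$ only at the translates of $u_0$. An *absorber* is a real invariant cylinder function $w$ such that

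* $w$ vanishes near $\mathcal I$;
* $F>0$ on $\Sigma_0=\Sigma\cap\{w=0\}$.

The second condition prevents a bubble from being trapped before it is absorbed. Absorbers exist, because (7) makes $\mathcal I$ disjoint from $\Sigma\cap\{F\le0\}$. Define

$$H_w=H-i\lambda\,w(\varepsilon\phi)^2,\qquad\lambda=\hbar^{-\beta},\quad0<\beta<\tfrac1{10}.$$

We first show that the false vacuum is the only long-lived state near zero energy. For small $\varepsilon$, every unit vector in the domain of $H$ satisfies

$$\|H\psi\|+\|w\psi\|+|\langle\Omega,\psi\rangle|\ge c.\tag{28}$$

Suppose instead that all three terms tend to zero along a sequence $\varepsilon\to0$. We may take $\psi\in C^\infty(H_0)$. Let $\chi$ be a cylinder function vanishing near $\Sigma$, and choose a stabilizer $K'$ with $\chi K'=0$. Then

$$\langle\chi\psi,H_{K'}\chi\psi\rangle={\rm Re}\langle\chi^2\psi,H\psi\rangle+O(\varepsilon^2)\to0,\qquad\langle\Omega,\chi\psi\rangle\to0.$$

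The gap in (B) forces $\chi\psi\to0$. Hence the distribution of any finite set of modes of $\varepsilon\phi$ concentrates on the projection of $\Sigma_0$.

On $\Sigma_0$ we have $F\ge2c_0>0$. Choose $C_0$ with $U+C_0\ge1$. The functional $F$ has lower degree than $V$, and is continuous on the compact sublevel sets of $U$. So for any $\delta>0$ there is a cylinder function $G$ with $G\ge c_0$ on $\Sigma_0$ and $F\ge G-\delta(U+C_0)$ everywhere. Applying (A) to $\tilde V=V-V'/\delta$ gives

$$\liminf\,\langle\psi,:\!F(\varepsilon\phi)\!:\psi\rangle\ge c_0-\delta C_0,$$

which is positive for small $\delta$.

On the other hand, $:\!F(\varepsilon\phi)\!:\,=i[H,\varepsilon\pi(1)]$. Applying (A) to $\tilde V=V+P$ gives $\varepsilon^2H_0\le2\varepsilon^2H+C$, so $\varepsilon\pi(1)\psi$ is bounded. The expectation of the commutator is therefore $O(\|H\psi\|)\to0$. This contradiction proves (28).

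We next construct the outgoing wave. As long as $w(u_s)=0$ we have $\partial_s\int\dot u_s\,dx=F[u_s]\ge2c_0$. The kinetic energy is bounded, so the bubble enters $\{w\neq0\}$ in a finite time. Choose $t_0$ just after its entry, with $F[u_s]>0$ on $[0,t_0]$. Then $\int\dot u_s\,dx$ increases throughout, so $t_0<t_{\rm rec}$. Put

$$v=\Psi-i\int_0^{t_0}a(s)\,\mathcal U(s)\Phi\,ds,\qquad a(s)=\exp\Big(-\lambda\int_0^sw(u_r)^2dr\Big).$$

Note that $a(t_0)=O(\varepsilon^\infty)$ and $v=\Omega+O(\varepsilon)$. Integration by parts gives

$$\varrho\equiv(H_w-E_0)v=a(t_0)\,\mathcal U(t_0)\Phi-i\lambda w^2\Psi+\lambda\int_0^{t_0}a(s)\big(w(u_s)^2-w^2\big)\mathcal U(s)\Phi\,ds.$$

By (14), $w\Psi$ is exponentially smaller than $\sqrt\Gamma$. Now use (23), and use (22) with $g=\sqrt\lambda\,w(u_s)a(s)$, for which $\int g^2\to\frac12$. We get

$$\|\varrho\|\le C\lambda\varepsilon^{1/2-\delta}\sqrt\Gamma,\qquad\lambda\|wv\|^2=\tfrac12\Gamma(1+o(1)).\tag{29}$$

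It remains to turn $v$ into an eigenvector. Let $\psi\perp v$ be a unit vector, and put $d=\|(H_w-z)\psi\|+|z|$. The imaginary part of $\langle\psi,(H_w-z)\psi\rangle$ gives $\lambda\|w\psi\|^2\le d$. Hence $\|H\psi\|\le d+C\sqrt{\lambda d}$. So (28) implies $d\ge3c_1/\lambda$ for some $c_1>0$.

Let $\Pi$ project onto $v^\perp$. The vector $\varrho'=(H_w^*-E_0)v=\varrho+2i\lambda w^2v$ is exponentially small. Therefore $\Pi H_w\Pi-z$ is bounded below by $c_1/\lambda$ on $v^\perp$ when $|z|\le c_1/\lambda$. It is invertible there, since the resolvent is compact.

The eigenvalues of $H_w$ in this disc are thus the solutions of

$$(z-E_0)\|v\|^2=\langle v,\varrho\rangle+\langle\varrho',v_1\rangle,\qquad v_1=-(\Pi H_w\Pi-z)^{-1}\Pi\varrho,$$

and the eigenvector is $v+v_1$. The right side is analytic and exponentially small, so Rouché's theorem gives exactly one solution. By (29), $\lambda\|v_1\|^2\le C\lambda^5\varepsilon^{1-2\delta}\Gamma$, which is $o(\Gamma)$ for small $\delta$ because $\beta<\frac1{10}$. Finally,

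$$-{\rm Im}\,z=\lambda\,\|w(v+v_1)\|^2/\|v+v_1\|^2 .$$

We have therefore proved the following. *Assume (I) and (II), and let $w$ be any absorber. For small $\hbar$, $H_w$ has exactly one eigenvalue $z$ with $|z|\le c_1\hbar^\beta$, and*

$$\boxed{\,-2\,{\rm Im}\,z=\Gamma_{\rm CC}\,\big(1+o(1)\big).}\tag{30}$$

The eigenvector is $\Omega+O(\sqrt\hbar)$ and $e^{-itH_w}$ is a contraction. So $e^{-itH_w}\Omega=e^{-izt}\Omega+O(\sqrt\hbar)$ for all $t\ge0$, and

$$\boxed{\,\sup_{t\ge0}\Big|\,\big|\langle\Omega,e^{-itH_w}\Omega\rangle\big|^2-e^{-\Gamma_{\rm CC}t}\Big|\to0\quad\text{as }\hbar\to0.}\tag{31}$$

The same law holds for any family of initial states that tends to $\Omega$.

### 3.4 Comparison to the WKB formula

* As in [3], the width is that of a resonance, and a wave packet argument relates it to the lifetime. The matching assumption made there is replaced by (18), which is proved.
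* In [3] the scale of the pre-factor is set by the oscillation period in the well and the size of the bubble. With the classical bounce action in the exponent, these quantities do not supply the factor $1/\hbar$ in (1). Equation (30) shows that this factor is present. Each collective coordinate contributes $\hbar^{-1/2}$.
* No infinite time is divided out. The factor $t$ in (27) arises because packets emitted at different times are nearly orthogonal.
* All the integrals converge, since the insertion $\theta'(Q)$ lifts the negative mode. That mode appears only through $1+\kappa g_N<0$, which makes the variance (25) positive. The factor $\frac12$ that is usually obtained from a contour prescription needs no separate argument.

## 4 Decay in a tilted double well

Any quartic potential with two unequal minima can be brought to the form

$$V'(\phi)=\lambda_0\,\phi(\phi-a_1)(\phi-a_2),\qquad\lambda_0>0,\quad0<2a_1<a_2.$$

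We show that (I) and (II) hold for all sufficiently large $L$. For these theories (27), (30) and (31) are therefore unconditional. No thin wall approximation is needed.

For (I), the constant solutions have $V(a_1)>0>V(a_2)$. A non-constant static solution has its minimum $u_{\min}$ in $(0,a_1)$. Its first integral gives $V(u)\ge V(u_{\min})>0$, so $U>0$.

For (II) we use two results on the plane.

* There is a unique positive solution $\phi_\infty$ vanishing at infinity, up to translations. It is radial and decays exponentially, and its two derivatives span the kernel of the linearized operator [8].
* Every bounded solution with non-negative Hessian depends on only one coordinate [9]. It is then constant or monotone. The three critical values of $V$ are distinct, so it is $0$ or $a_2$.

Let $v_L$ be any bounce of least action $B_L=\int|\partial_tv_L|^2$. The maximum principle gives $0\le v_L\le a_2$ and $\max v_L\ge a_1$. Cutting off $\phi_\infty$ in $x$, and adding a short downhill segment to reach $\Sigma$, gives $\limsup B_L\le B_\infty=\int|\partial_t\phi_\infty|^2$.

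By section 2.1, the Hessian of $v_L$ is non-negative on functions supported in $t<0$. So every local limit of translates with $t\to-\infty$ and $L\to\infty$ is $0$ or $a_2$. Each $v_L$ decays, so by connectedness $v_L\to0$ as $|t|\to\infty$, uniformly in $x$ and in large $L$.

A local limit of spatial translates of $v_L$ has $\int|\partial_tv|^2\le B_\infty$. Its own limits as $|x|\to\infty$ are independent of $t$, hence zero. So it is either $0$ or a translate of $\phi_\infty$. Centering at the maximum gives $\phi_\infty$, which uses up all the action, so every other limit is zero. Thus $v_L-\phi_\infty\to0$ uniformly on $|x|\le L/2$. In particular $v_L(0,\cdot)$ has minimal period $L$.

Suppose now that along a sequence $L\to\infty$ there is a null vector orthogonal to $\partial_tv_L$ and $\partial_xv_L$. Normalize it in the supremum norm. Outside a fixed disc $V''(v_L)\ge m^2/2$, so the maximum principle gives uniform exponential decay. A subsequence converges to a nonzero null vector on the plane, orthogonal to both derivatives of $\phi_\infty$. This is impossible.

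The same argument applies to the normalized difference of two least action bounces. Center both so that they are orthogonal to $\partial_x\phi_\infty$ on $|x|\le L/2$. Their difference is even in $t$, so it is also orthogonal to $\partial_t\phi_\infty$, and it must vanish for large $L$. This proves (II).

### 4.1 Cutoff theories in any dimension

Consider (2) on a torus of dimension $d$ and side $L$, keeping only momenta $|k|\le\Lambda$. Assume (I) and (II) for the cutoff theory, with $d+1$ zero modes and with no nontrivial translation fixing $u_0$.

We used one space dimension for Sobolev embeddings and for bounds on Wick polynomials. These are automatic with finitely many modes. In sections 2 and 3 the maximum principle was used only for (7), so we now assume $F[u_0]\neq0$.

The only other change is that there are $d$ angles. Then $\mathcal N=(\kappa/2\pi\varepsilon^2)^{(d+1)/2}e^{-b/\varepsilon^2}$ and $\|JD_s\psi\|\le C\varepsilon^{d/2}$, which leaves all relative errors unchanged. The quantities $g_D$ and $v_P=\frac\kappa2(1+\kappa g_D)^{-1}$ become $d\times d$ matrices, and $\det(1+\kappa g_D)$ cancels as before. The factor $2\kappa/\|Z_x\|^2$ becomes $(2\kappa)^d$ divided by the Gram determinant of the spatial zero modes. Hence (27), (30) and (31) hold with

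$$\Gamma_{\rm CC}=L^d\,\frac{\sqrt{\det\langle\partial_\mu\phi_b,\partial_\nu\phi_b\rangle}}{(2\pi\hbar)^{(d+1)/2}}\;|\mathcal D|^{-1/2}e^{-B/\hbar},$$

where the power of the regulator in (4) is now $-(d+1)$. We claim no uniformity in $\Lambda$.

### 4.2 Comments on earlier work

Multidimensional WKB methods for tunneling were developed in [10]. Schmid [11] matched the wave function at the caustic and recovered the bounce formula. Path integral and real time derivations are given in [12]. These works do not bound the errors in a continuum theory.

For finitely many degrees of freedom, resonance widths have rigorous asymptotic expansions to all orders [13]. In that setting those results go to higher order than section 4.1. Their estimates are for a fixed dimension, so they do not cover (2).

With infinitely many degrees of freedom, the closest results we know are bounds. Aida [14] bounded the level splitting of a symmetric $P(\phi)_2$ double well from above, with an exponent given by the Agmon distance. Yin, Surace and Lucas [15] proved lower bounds on false vacuum lifetimes in lattice models. A sharp pre-factor containing $\det_2$ is known for the different problem of thermal activation in the stochastic Allen–Cahn equation [16].

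Several of our ingredients have precedents. Computing a rate from the residual of a truncated state goes back to Bardeen [17]. Jin and Swaim [18] recently combined this with a stabilized Hamiltonian, Euclidean evolution and a Gaussian ansatz for the spectral density. Restricting the integral to subcritical configurations follows [19]. Variational problems like that of section 2.1 appear in [20]. The Appendix uses the variational method of Barashkov and Gubinelli [22], which has been applied to Laplace expansions in a fixed Euclidean volume [23].

Our results agree with the absence of decay found in [4], where the cancellation comes from periodic orbits in the true well. Equation (27) stops before the first classical return, and the absorber in (30) removes the returns.

## 5 Conclusions

We have derived the decay rate of the false vacuum from the Hamiltonian of an interacting continuum field theory, with the errors controlled. The answer is the Callan–Coleman formula, including its renormalized determinant. It gives the emission rate in the closed system. With an absorber it gives the width of the resonance and the exponential decay law, independently of which absorber is used.

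The results hold to leading relative order, with $\hbar\to0$ at fixed $L$. We have not treated the closed system in infinite volume, the removal of the cutoff above two spacetime dimensions, or instabilities generated by loops, such as that of the Higgs vacuum.

## Appendix: On the semi-classical limit of the functional integrals

Estimates (A)–(D) follow from one inequality. Let $\eta$ be the free field on the cylinder or on a torus. If $A$ and $e^{-A}$ are square integrable, the Boué–Dupuis formula [21, 22] implies

$$-\ln\mathbb E\,e^{-A(\eta)}\ \ge\ \mathbb E\inf_{h\in H^1}\Big\{A(\eta+h/\varepsilon)+\frac{\|h\|_m^2}{2\varepsilon^2}\Big\},\qquad\|h\|_m^2=\int\big(|\nabla h|^2+m^2h^2\big).\tag{32}$$

Integrability at fixed $\varepsilon$ is Nelson's estimate [6].

**The basic bound.** Let the background $\bar\phi$ be $0$ or $\phi_b$, and expand $\varepsilon^{-2}\!:\!P(\bar\phi+h+\varepsilon\eta)\!:$. The terms without $\eta$ are classical. The other terms without $h$ have mean zero on the cylinder, and mean $O(1)$ on a fixed torus. The mixed terms are

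$$\varepsilon^{i-2}\int a\,h^k:\!\eta^i\!:,\qquad a\propto P^{(i+k)}(\bar\phi),\quad i,k\ge1,\quad i+k\le2n.$$

Divide the interaction region into cells $\square$ of unit duration, and put $Y_\square=\int_\square(|\dot h|^2+Y[h])dt$. For $r$ slightly above $1$,

$$\|h^k\|_{L^r(\square)}\le CY_\square^{k/2n},\qquad\|h^k\|_{W^{1,r}(\square)}\le CY_\square^{k/2}.$$

For small $s>0$, the Wick powers have norms in the dual of $W^{s,r}(\square)$ with finite moments of all orders. Let $X_\square\ge1$ bound these norms, and also the supremum over the cell of the chosen spatial modes of $\eta$. Since $k\le2n-1$, interpolation with $s$ small gives an exponent $\varsigma\in[\frac34,1)$ such that

$$\Big|\int_\square a\,h^k:\!\eta^i\!:\Big|\le C\|a\|_{C^1(\square)}X_\square\times\begin{cases}Y_\square^{1/2},&k=1,\\ Y_\square^{\varsigma},&k\ge2.\end{cases}$$

By Young's inequality, each mixed term other than $i=k=1$ is at most $\delta\varepsilon^{-2}Y_\square+C_\delta\varepsilon^2X_\square^C$. The term $i=k=1$ is at most $\delta\varepsilon^{-2}Y_\square+C_\delta\|a\|_{C^1(\square)}^2X_\square^2$. On the cylinder its coefficient $P''(\bar\phi)$ decays exponentially, so these errors are summable.

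The function $K$ is Lipschitz and vanishes within a fixed distance of the background. Hence

$$|K(\bar\phi+h+\varepsilon\eta)-K(\bar\phi+h)|\le C\varepsilon X_\square\big(Y_\square^{\varsigma}+\varepsilon^3X_\square^3\big),$$

which is estimated in the same way.

Summing over cells, the functional in (32) may be replaced by its classical value. The cost is $\delta\varepsilon^{-2}\sum Y_\square$, plus a random variable of mean at most $C_\delta(1+\varepsilon^2T)=O(1)$. Adding $\varepsilon^{-2}G$, with $G$ Lipschitz in the chosen modes on a fixed time interval, costs a further $O(\varepsilon^{-1})$.

**Proof of (A).** We have $e^{-\inf{\rm spec}}\le{\rm Tr}\,e^{-(\tilde H+G/\varepsilon^2)}$. The trace is ${\rm Tr}\,e^{-H_0}$ times an expectation on the torus of unit period [6]. The classical periodic action is at least $\inf(\tilde U+G)$, and also at least $c\sum Y_\square-C$. Apply (32), and let $\delta\to0$ after $\varepsilon\to0$.

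**Proof of (B).** On a torus of any fixed period $t$, the stabilized action is at least $c\sum Y_\square$. So (32) bounds the interaction weight in $L^p$ for some $p>1$. The weight also tends to $1$ in probability. Hence ${\rm Tr}\,e^{-tH_K}\to{\rm Tr}\,e^{-tH_0}$ for every $t>0$. By the continuity theorem for Laplace transforms, the eigenvalues converge with their multiplicities. This gives the gap.

The Rayleigh–Schrödinger series for (2) has coefficients that are polynomials in the field, and no first order energy shift. The operator $\varepsilon^{-2}K(\varepsilon\phi)$ is $O(\varepsilon^\infty)$ on each coefficient. The truncated series is therefore an approximate eigenvector of $H_K$ to any order, and the gap makes it asymptotic to the ground state.

**Proof of (C).** Approximating from below, we may take $G$ bounded and Lipschitz. The infima converge because the sublevel sets of $f$ are weakly compact. We bound $1+R$ by $e^{\delta R/\varepsilon^2}$.

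Let $f_T$ be $f$ with $P$ and $K$ omitted for $t<-T$. By (3),

$$f_T(h)\ge c\,\mathcal Y_T(h)-C,\qquad\mathcal Y_T(h)=\|h\|_{\mathcal X}^2+\int_{-T<t<0}h^{2n},\tag{33}$$

uniformly in $T$. Apply (32) to the right side of (11), with $\bar\phi=0$. The classical functional is the sum of $f_T+G-\delta R$ over the two half cylinders. The integrand of $f_T$ is non-negative before $-\tau$, so weak compactness gives $\liminf_{T\to\infty}\inf(f_T+G)\ge\inf(f+G)$. By (33), the terms proportional to $\delta$ change the infimum by $O(\delta)$. Let $\delta\to0$.

**Proof of (D).** We claim that for large $T$

$$(f_T+G_*)(\phi_b+h)-b\ \ge\ c\,\mathcal Y_T(h)-Ce^{-cT}.\tag{34}$$

For small $h$ this follows from the coercivity of $q_\kappa$ and the decay of $\phi_b$. For large $h$ it follows from (33). In between, a violating sequence would converge weakly to a minimizer of $f+G_*$, which must be $\phi_b$. It would then converge strongly, as in section 2.2, which is a contradiction.

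Since $dG_*(\phi_b)=0$, the mixed terms from $G_*$ on its finitely many cells are at most $C\varepsilon^{-1}XY^{1/2}+CX^2$. They are covered by the basic bound.

Apply (32) with $A=p(A_T+\Theta A_T)$. On each half cylinder the classical part is $\varepsilon^{-2}$ times

$$p\big\{(f_T+G_*)(\phi_b+h)-b\big\}-\tfrac12(p-1)\|h\|_m^2 .$$

By (34), for $p-1$ and $\delta$ small this exceeds $p\,\delta\sum Y_\square$, up to $O(e^{-cT})$. The right side of (32) is therefore bounded below uniformly in $\varepsilon$, which proves (D).
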